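\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Deterministic Almost-Linear-Time Algorithms\\ for Arboricity and Related Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes the \emph{cut hierarchy} of an undirected graph with $m$ edges and polynomially bounded integer weights in $m^{1+o(1)}$ time. The hierarchy determines the arboricity, the strength, and the ideal edge loads. Cen, Fleischmann, Li, Li, and Panigrahi (2025) computed arboricity in $\sqrt n\,m^{1+o(1)}$ time and the hierarchy in $nm^{1+o(1)}$ time, using randomization. Both bounds were recently improved to $m^{1+o(1)}$ by Monte Carlo algorithms, but the deterministic bounds for weighted graphs remained at $mn$ or more. Our algorithm also applies to weighted hypergraphs, in time almost linear in their size.

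The main ingredient is a deterministic $m^{1+o(1)}$-time algorithm for augmenting the rooted connectivity of a weighted directed graph. In particular, it finds an exact directed global minimum cut, improving on the deterministic $\tO(mn)$ bound of Hao and Orlin (1994).
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be an undirected graph on $n$ vertices and $m$ edges, in which each edge $e$ has an integer weight $c_e$ between $1$ and $C$. Its \emph{arboricity} is the least number of forests needed to cover every edge $e$ exactly $c_e$ times. After the polynomial-time algorithms of Picard and Queyranne~\cite{PQ82}, Padberg and Wolsey~\cite{PW84}, and Gabow and Westermann~\cite{GW92}, Gabow~\cite{Gab95} computed arboricity deterministically in $\tO(mn)$ time.\footnote{The notation $\tO(\cdot)$ suppresses polylogarithmic factors. Outside formal statements, we take $C$ to be polynomial in the input size.} This bound stood until Cen, Fleischmann, Li, Li, and Panigrahi~\cite{CFL25} reduced the problem to logarithmically many maximum flows and directed global minimum cuts. With the directed cut algorithm of~\cite{CLN22}, their reduction takes randomized $\sqrt n\,m^{1+o(1)}$ time. Fleischmann, Li, Saranurak, and Wang~\cite{FLSW26} then gave a randomized $m^{1+o(1)}$-time algorithm for directed minimum cut, and hence for arboricity. In \emph{unweighted} multigraphs, even an optimal partition into forests can now be found in $m^{1+o(1)}$ time~\cite{FSWZ26}, and Gholami et al.~\cite{GHJ26} do so deterministically. To run these algorithms on a weighted graph, however, one must replace each edge $e$ by $c_e$ parallel copies.

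Arboricity is one of several parameters encoded by the \emph{cut hierarchy}. For a partition $\cP$ of $V$ with at least two sides, let $d(\cP)$ be the weight of the edges that it cuts, and call $d(\cP)/(|\cP|-1)$ its \emph{cut ratio}. The least cut ratio is the \emph{strength} of $G$. The hierarchy is formed by splitting $G$ along the finest partition of least ratio and continuing inside every side. It represents the principal sequence of partitions~\cite{Nar91} and determines Thorup's \emph{ideal loads}~\cite{Tho01}. Cen et al.~\cite{CFL25} computed it in randomized $nm^{1+o(1)}$ time. Chandrasekaran and Sagar~\cite{CS26} improved this to randomized $m^{1+o(1)}$ time by extending the method of~\cite{FLSW26}.

Both almost-linear algorithms for weighted graphs are Monte Carlo. They repeatedly resample a spanning tree until it is likely to cross an unknown optimal solution as few times as possible. Without randomness, no bound below $mn$ was known for weighted graphs, to our knowledge. The best bounds were $\tO(mn)$ for arboricity~\cite{Gab95} and for directed minimum cut~\cite{HO94}, and about $n$ maximum flows for strength~\cite{Bar92}.

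\subsection{Our Results}

We solve all of these problems deterministically in almost-linear time. For polynomially bounded weights, this is optimal up to the $m^{o(1)}$ factor.

\begin{restatable}{theorem}{thmHierarchy}\label{thm:hierarchy}
The cut hierarchy of a connected undirected graph with $m$ edges and weights in $\{1,\dots,C\}$ can be computed deterministically in $m^{1+o(1)}\log^2(2C)$ time. The same holds for a connected hypergraph, with $m$ replaced by its size $p=|V|+\sum_{e\in E}|e|$.
\end{restatable}

\begin{corollary}\label{cor:arboricity}
The arboricity, the fractional arboricity, the strength, and all ideal loads can be computed deterministically within the time bounds of Theorem~\ref{thm:hierarchy}.
\end{corollary}

For hypergraphs, these parameters describe covering and packing in the hypergraphic matroid~\cite{FKK03}. Ba\"iou and Barahona~\cite{BB21} gave polynomial-time algorithms for hypergraph strength and arboricity. We know of no earlier exact almost-linear algorithm for them, even a randomized one.

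The same method gives a deterministic counterpart of the result of~\cite{FLSW26}.

\begin{theorem}\label{thm:mincut}
A global minimum cut of a directed graph with $m\ge n$ arcs and weights in $\{1,\dots,C\}$ can be computed deterministically in $m^{1+o(1)}\log^2(2C)$ time.
\end{theorem}

Both theorems come from an algorithm for \emph{rooted connectivity augmentation}. Here we are given a digraph on $V\cup\{t\}$ and an integer $\lambda\ge1$. We must add arcs into $t$, of least total capacity, so that every nonempty $X\subseteq V$ has outgoing capacity at least $\lambda$. Write $d^+(X)$ for the capacity leaving $X$. Call $z\in\mathbb R_{\ge0}^V$ \emph{feasible} if $d^+(X)+z(X)\ge\lambda$ for every nonempty $X\subseteq V$.

\begin{restatable}{theorem}{thmAugment}\label{thm:augment}
Suppose that a digraph on $V\cup\{t\}$ has $O(M)$ vertices and arcs, and that its capacities and $\lambda$ are integers bounded by $C$. In deterministic $M^{1+o(1)}\log(2C)$ time, one can compute a feasible integer vector $z$ and disjoint nonempty sets $X_1,\dots,X_k\subseteq V$, where $k\ge0$, such that every $d^+(X_i)<\lambda$ and
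\[
z(V)=\sum_{i=1}^k\bigl(\lambda-d^+(X_i)\bigr).
\]
In particular, $z$ minimizes $z(V)$ among all feasible vectors.
\end{restatable}

\subsection{Our Techniques}

We do not sample or pack trees. Our starting point is the standard greedy algorithm for augmentation (see, e.g., Frank~\cite{Fra92}). It visits the vertices in any order, and gives each the least value $z(v)$ that repairs the sets whose last vertex is $v$. This costs one maximum flow per vertex. Quanrud's \emph{shrink-wrapping} technique~\cite{Qua26} batches such flows by divide and conquer, and it is fast when sets with small cuts have small volume. Quanrud used it to approximate directed minimum cuts. For an exact answer, we must obtain the volume condition without perturbing the cut values.

Our main structural result is that a good \emph{vertex order} suffices. We find an order in which every set $X$ that avoids the last $k$ vertices has volume at most $M^{o(1)}\cdot\frac Mk\cdot\frac{d^+(X)+z(X)}{\lambda}$. This holds for all feasible $z$ at once, including the one that the greedy algorithm has yet to compute. Thus the $k$-th vertex from the end costs about $M/k$, and these costs sum to $M^{1+o(1)}$. The suffixes of the order play a role similar to the shrinking terminal sets of Li and Panigrahi~\cite{LP20} in undirected graphs.

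The order is read off from a \emph{guide}. This is an acyclic graph on the same vertices in which, after scaling, every vertex has outgoing capacity at least $\lambda$ and no cut is much larger than in the augmented input. We build it from a directed expander hierarchy of the kind developed in~\cite{BBST24,BBLST25}. Such hierarchies were used by Jiang, Long, Saranurak, and Wang~\cite{JLSW25} to approximate directed minimum cuts. Haeupler, Jiang, and Saranurak~\cite{HJS26} approximate flows by acyclic graphs that contain several copies of each vertex. In our algorithm, the approximation factor of the guide affects only the running time.

To pass to undirected graphs and hypergraphs, we maximize $\lambda|\cP|-d(\cP)$ over partitions $\cP$. The hierarchy then follows by bisection on $\lambda$, as in~\cite{CS26}. If the edges can be oriented with load at most $\lambda$ on each vertex, the networks of Goldberg~\cite{Gol84} and Gabow~\cite{Gab95}, also used in~\cite{CFL25}, turn this maximization into an augmentation problem. (See~\cite{AK24} for a related link between forest packing and augmentation.) In general, no such orientation exists. We therefore grow the edge weights from zero, doubling their increments while keeping them orientable, and contract dense sets as they appear. The doubling is reminiscent of congestion balancing~\cite{BPS20}. We show that $O(\log^3p)$ augmentation calls suffice.

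\smallskip\noindent{\bf Roadmap.}
Section~\ref{sec:structure} constructs the guide and the vertex order. Section~\ref{sec:directed} uses the order to prove Theorems~\ref{thm:augment} and~\ref{thm:mincut}. Section~\ref{sec:hierarchy} proves Theorem~\ref{thm:hierarchy} and Corollary~\ref{cor:arboricity}. Appendix~\ref{sec:expander} derives the directed expander decomposition that we need from the known undirected one.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation for Directed Cuts and Flows}

For a vector $x$ and a set $S$ of indices, $x(S)$ is the sum of the entries indexed by $S$. Arithmetic on integers that are polynomial in $C$ and the input size takes unit time.

Our digraphs have vertex set $V\cup\{t\}$, integer capacities $w$, no loops, and no arcs out of $t$. We write $w(X,Y)$ for the capacity of the arcs from $X$ to $Y$. For $X\subseteq V$, put $\overline X=(V\cup\{t\})\setminus X$, so that $d^+(X)=w(X,\overline X)$. The function $d^+$ is submodular. The \emph{volume} $\vol(v)$ is one plus the \emph{number} of arcs leaving $v$. We set $M=\vol(V)$ and assume $M\ge2$.

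\begin{theorem}[\cite{vdB23}]\label{thm:flow}
In a network with $k$ arcs, integer capacities and demands bounded by $C$, and costs in $\{-1,0,1\}$, an integral minimum-cost flow can be computed deterministically in $k^{1+o(1)}\log(2C)$ time. The same bound holds for maximum flow and minimum $s$-$t$ cut.
\end{theorem}

Given $R\subseteq V$ and integer vertex weights $a$, one minimum cut in a network of size $O(\vol(R))$ minimizes $d^+(X)+a(X)$ over $X\subseteq R$. Indeed, merge $\overline R$ into the sink, join each vertex of positive weight to the sink, and join a source to each vertex of negative weight, with capacity $|a(v)|$ in both cases.

\subsection{Cut Ratio and Optimal Partitions}

We treat graphs and hypergraphs together. An edge is a set of at least two vertices, and parallel edges are allowed. We write $E[S]$ for the edges contained in $S$, and $G[S]=(S,E[S])$. A partition \emph{cuts} an edge if no side contains it, and $d(\cP)$ is the total weight cut. Contracting $S$ deletes $E[S]$ and identifies the vertices of $S$ in the other edges. Let $\sigma(S)$ be the strength of $G[S]$, with $\sigma(S)=\infty$ if $|S|=1$.

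For $\lambda>0$, the \emph{value} of a partition $\cP$ is $\lambda|\cP|-d(\cP)$. The partition $\{V\}$ is allowed here. A partition of maximum value is \emph{$\lambda$-optimal}.

\begin{fact}\label{fact:merge}
The following hold for any nonnegative edge weights.
\begin{enumerate}
\item[(a)] Every side $S$ of a $\lambda$-optimal partition has $\sigma(S)\ge\lambda$.
\item[(b)] If $S$ meets exactly $k\ge2$ sides of a partition, then merging these sides raises the value by at least $(\sigma(S)-\lambda)(k-1)$. Hence contracting disjoint sets of strength at least $\lambda$ preserves the maximum value.
\end{enumerate}
\end{fact}
\begin{proof}
Replacing a side $S$ by a minimum ratio partition $\cQ$ of $G[S]$ changes the value by $(\lambda-\sigma(S))(|\cQ|-1)$. This gives (a). In (b), the cut edges of $E[S]$ weigh at least $\sigma(S)(k-1)$, and none of them is cut after the merge.
\end{proof}

\subsection{Cut Hierarchy}

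Let $G$ be connected. Following~\cite{CFL25}, its (canonical) \emph{cut hierarchy} is the tree with root $V$ in which the children of each non-singleton node $S$ form the minimum ratio partition of $G[S]$ with the most sides. Call a number \emph{critical} if it is a fraction with denominator less than $n$. Call every other positive number \emph{generic}. All finite strengths are critical. The next lemma is a form of the principal sequence of partitions~\cite{Nar91}. Its proof also shows that the hierarchy is well defined.

\begin{lemma}\label{lem:principal}
For generic $\lambda$, there is a unique $\lambda$-optimal partition $\cP_\lambda$, and its sides are the maximal sets of strength greater than $\lambda$. Thus $\cP_\lambda$ gets finer as $\lambda$ grows. The nodes of the cut hierarchy are exactly the sides of these partitions. The children of a non-singleton node $S$ are the sides of $\cP_\lambda$ inside $S$, for any $\lambda$ strictly between $\sigma(S)$ and the next critical number.
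\end{lemma}
\begin{proof}
By Fact~\ref{fact:merge}, each side of a $\lambda$-optimal partition has strength greater than $\lambda$, and each set of strength greater than $\lambda$ lies in one side. This proves the first two sentences.

Let $\sigma=\sigma(V)$. For generic $\lambda<\sigma$, we have $\cP_\lambda=\{V\}$. Between $\sigma$ and the next critical number, $\cP_\lambda$ is a fixed partition $\cP$. By continuity, $\cP$ is $\sigma$-optimal. It beats every other $\sigma$-optimal partition just above $\sigma$, so it has more sides than each of them. The $\sigma$-optimal partitions are $\{V\}$ and the minimum ratio partitions. So $\cP$ consists of the children of $V$. For generic $\lambda>\sigma$, every set of strength greater than $\lambda$ lies in a side $S$ of $\cP$. Hence $\cP_\lambda$ is the union of the $\lambda$-optimal partitions of the hypergraphs $G[S]$. The lemma follows by induction on these sides, with the same set of critical numbers.
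\end{proof}

\section{Structure of Directed Cuts}\label{sec:structure}

Fix a digraph on $V\cup\{t\}$ and an integer $\lambda\ge1$. This section constructs the vertex order used by our augmentation algorithm.

\subsection{Guides and Blocks}

\begin{defn}
A \emph{$K$-guide} is an acyclic digraph $H$ on $V\cup\{t\}$ with integer capacities, together with an integer $\theta\ge1$, such that:
\begin{enumerate}
\item[(G1)] $d_H^+(\{v\})\ge\theta$ for every $v\in V$;
\item[(G2)] $d_H^+(X)/\theta\le K\,(d^+(X)+z(X))/\lambda$ for every feasible $z$ and every $X\subseteq V$.
\end{enumerate}
\end{defn}

The arcs of a guide need not belong to the input digraph.

\begin{restatable}[Guide]{lemma}{lemGuide}\label{lem:guide}
A $K$-guide with $K=M^{o(1)}$ can be computed deterministically in $M^{1+o(1)}$ time.
\end{restatable}

We first show how a guide yields the order.

\begin{lemma}[Blocks]\label{lem:blocks}
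In deterministic $M^{1+o(1)}$ time, one can partition $V$ into blocks $B_0,\dots,B_h$, where $h=\lfloor\log_2M\rfloor$ and $|B_i|\le M/2^i$, with the following property for some $K=M^{o(1)}$. For every feasible $z$, every $i$, and every $X\subseteq B_0\cup\dots\cup B_i$,
\begin{equation}\label{eq:local}
\vol(X)\le 2^{i+1}K\cdot\frac{d^+(X)+z(X)}{\lambda}.
\end{equation}
\end{lemma}
\begin{proof}
Take the guide $H$ of Lemma~\ref{lem:guide}. For each $j=0,\dots,h+1$, construct a set $Z_j$ as follows. Place $\theta\vol(v)$ tokens on every $v\in V$, and scan $V$ in topological order. If $v$ holds at least $2^j\theta$ tokens, add it to $Z_j$ and leave the tokens there. Otherwise, send all its tokens along its outgoing arcs in $H$, putting on each arc at most $2^j$ times its capacity. This is possible by (G1). We store only token counts, so a scan takes time linear in the size of $H$.

There are $\theta M$ tokens, so $|Z_j|\le M/2^j$. Note that $Z_0=V$ and $Z_{h+1}=\emptyset$. If $X\cap Z_j=\emptyset$, then every token that starts in $X$ leaves $X$. Therefore
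\begin{equation}\label{eq:tokens}
\theta\vol(X)\le2^jd_H^+(X).
\end{equation}
Put $v$ in $B_i$ for the largest $i$ with $v\in Z_i$. Then $B_i\subseteq Z_i$, and $B_0\cup\dots\cup B_i$ is disjoint from $Z_{i+1}$. Now \eqref{eq:tokens} and (G2) give \eqref{eq:local}.
\end{proof}

The rest of the section proves Lemma~\ref{lem:guide}.

\subsection{An Expander Hierarchy}

\noindent{\bf Rounding.}
Put $L=\lceil3\sqrt{\log_2M}\,\rceil$, $\Lambda=2^L$, $\theta=M$, and $\lambda'=2(L+1)\theta$. Note that $\Lambda=M^{o(1)}$. Replace each capacity $w_a$ by $\lfloor2\lambda'\min(w_a,\lambda)/\lambda\rfloor$, and delete arcs of capacity zero. Let $d'$ be the new cut function. For a feasible $z$, put $z'=2\lambda'z/\lambda$. Truncating capacities at $\lambda$ preserves feasibility, and rounding down loses at most $M$ in any cut. Hence every nonempty $X$ satisfies
\[
\lambda'\le2\lambda'-M\le d'(X)+z'(X)\le\frac{2\lambda'}{\lambda}\bigl(d^+(X)+z(X)\bigr).
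\]
So a $K$-guide for the new instance is a $2K$-guide for the old one. For the rest of this section, we may therefore assume that
\[
\lambda=2(L+1)\theta,
\]
and that the total capacity is at most $4(L+1)M^2<M^9\le\Lambda^L$.

\smallskip\noindent{\bf The hierarchy.}
An arc is \emph{backward} for an ordered partition of $V$ if it goes from a later part to an earlier one. For vertex weights $\nu$, write
\[
\mu_\nu(U,X)=\min\{\nu(U\cap X),\ \nu(U\setminus X)\}.
\]
The following decomposition is proved in Appendix~\ref{sec:expander}.

\begin{restatable}{lemma}{lemExpander}\label{lem:expander}
Let the capacities, the vertex weights $\nu\ge0$, and a parameter $\Lambda\ge1$ be integers bounded by $M^{O(1)}$. In deterministic $M^{1+o(1)}$ time, one can compute an ordered partition $\cU$ of $V$ whose backward arcs have total capacity at most $\nu(V)/\Lambda$, such that every $X\subseteq V$ satisfies
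\[
\sum_{U\in\cU}\mu_\nu(U,X)\le\Lambda M^{o(1)}\,d^+(X).
\]
\end{restatable}

Let $\cU_0$ consist of the singletons in any order. For $j=1,\dots,L$, let $\nu_j(v)$ be the capacity of the backward arcs of $\cU_{j-1}$ with tail $v$. Obtain $\cU_j$ by applying Lemma~\ref{lem:expander} to the whole digraph with weights $\nu_j$. The backward capacity falls by a factor of at least $\Lambda$ at each step. So $\cU_L$ has no backward arcs.

Sort $V$ lexicographically by position in $\cU_L$, then in $\cU_{L-1}$, and so on down to $\cU_0$. Put $t$ last, and call this order $\prec$. A \emph{$k$-cell} is a part of the common refinement of $\cU_k,\dots,\cU_L$. Every cell is an interval of $\prec$, and the $0$-cells are the singletons.

An arc $(u,v)$ is \emph{forward} if $u\prec v$. Otherwise it has \emph{level} $j$, where $j-1$ is the largest index such that $\cU_{j-1}$ separates $u$ from $v$. Such an arc is backward for $\cU_{j-1}$, so $1\le j\le L$. The definitions give the following fact.

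\begin{fact}\label{fact:levels}
An arc leaving a $k$-cell is either forward or of level greater than $k$. The arcs of level $j$ with tails in a set $S$ have total capacity at most $\nu_j(S)$.
\end{fact}

\subsection{Constructing the Guide}

For each $j\ge1$ and $U\in\cU_j$, we line up $\nu_j(U)$ \emph{units}, numbered from $1$. Each $u\in U$ owns $\nu_j(u)$ consecutive units, and the owners appear in the order $\prec$.

Every $v\in V$ chooses its outgoing arcs in $H$ by a sequence of \emph{trials}, starting with $k=0$. In trial $(v,k)$, let $I$ be the $k$-cell containing $v$. Treat $\overline I$ as one sink, and look for an integral flow of value $\lambda/2=(L+1)\theta$ from $v$ to this sink. Then apply the first rule that fits.
\begin{enumerate}
\item If there is no such flow, add the arc $(v,t)$ with capacity $\theta$, and stop.
\item If the forward arcs leaving $I$ carry at least $\theta$ flow in total, then for each such arc $(u,u')$, add an arc $(v,u')$ whose capacity is the flow on $(u,u')$. Stop.
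\item Otherwise, by Fact~\ref{fact:levels}, there is a $j>k$ such that the level-$j$ arcs leaving $I$ carry at least $\theta$ flow. In particular, $\nu_j(I)\ge\theta$. Let $U$ be the part of $\cU_j$ containing $I$.
\begin{enumerate}
\item[(a)] If the vertices of $U$ after $v$ own at least $\theta$ units, call the first $\theta$ of these units the \emph{window} of $v$. Add an arc from $v$ to each of their owners, with capacity equal to the number of window units it owns. Stop.
\item[(b)] Otherwise, continue with trial $(v,j)$.
\end{enumerate}
\end{enumerate}
The level rises with each trial, so the process ends. Every added arc goes forward in $\prec$. Thus $H$ is acyclic, and it satisfies (G1). The next two lemmas bound the overlap between trials.

\begin{lemma}\label{lem:overlap}
Each vertex lies in the cell of at most $\Lambda$ trials.
\end{lemma}
\begin{proof}
Let $a_k$ be the largest number of trials $(v,k)$ that share one $k$-cell. Then $a_0=1$. Fix $j\ge1$ and $U\in\cU_j$. Suppose $v\in U$ reaches trial $(v,j)$ from a trial $(v,k)$ with cell $I$. Then $I\subseteq U$ and $\nu_j(U)\ge\nu_j(I)\ge\theta$.

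Let $q$ be the owner of the $\theta$-th unit from the end of $U$. Fewer than $\theta$ units come after $v$, so $q\preceq v$. Since $I$ owns at least $\theta$ units, its first vertex is no later than $q$. As $I$ is an interval containing $v$, it contains $q$.

The vertex $q$ depends only on $j$ and $U$. So at most $\sum_{k<j}a_k$ vertices of $U$ reach level $j$, and $a_j\le\sum_{k<j}a_k$. It follows that $a_0+\dots+a_L\le2^L=\Lambda$.
\end{proof}

\begin{lemma}\label{lem:window}
For each $j$ and $U\in\cU_j$, every unit of $U$ lies in at most $2\Lambda$ windows.
\end{lemma}
\begin{proof}
Suppose that a trial with cell $I$ creates a window containing unit $y$. Let $I$ own the units $\alpha+1,\dots,\beta$, so $\beta-\alpha\ge\theta$. The window is $r+1,\dots,r+\theta$ for some $\alpha\le r\le\beta$. Hence $\alpha<y\le\beta+\theta$. If $y\le\beta$, then $I$ contains the owner of unit $y$. Otherwise $\alpha<y-\theta\le\beta$, and $I$ contains the owner of unit $y-\theta$. Apply Lemma~\ref{lem:overlap} to these two owners.
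\end{proof}

We can now finish the proof of the main lemma of this section.

\lemGuide*
\begin{proof}
To verify (G2), fix a feasible $z$ and a set $X\subseteq V$. Let $I_v$ be the cell of the last trial of $v$, and put
\[
\gamma_v=w(X\cap I_v,\overline X)+z(X\cap I_v).
\]
By Lemma~\ref{lem:overlap},
\begin{equation}\label{eq:gamma}
\sum_{v\in X}\gamma_v\le\Lambda\bigl(d^+(X)+z(X)\bigr).
\end{equation}
The \emph{contribution} of $v\in X$ is the capacity in $H$ from $v$ to $\overline X$. We bound it according to the rule at which $v$ stopped. When the last trial has a flow, decompose it into paths from $v$, discarding cycles. All arcs of these paths have tails in $I_v$. So the paths that leave $X$ at some point carry at most $\gamma_v$ flow in total.

\emph{Rule 1.} By max-flow min-cut, there is a set $Y$ with $v\in Y\subseteq I_v$ and $d^+(Y)<\lambda/2$. An arc leaving the nonempty set $X\cap Y$ either leaves $Y$ or ends in $\overline X$. Feasibility of $z$ gives
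\[
\lambda\le d^+(X\cap Y)+z(X\cap Y)\le d^+(Y)+\gamma_v.
\]
So $v$ contributes at most $\theta\le\lambda/2\le\gamma_v$.

\emph{Rule 2.} The contribution is the flow on paths that end with a forward arc into $\overline X$. These paths leave $X$, so it is at most $\gamma_v$.

\emph{Rule 3(a).} Fix $j$ and $U\in\cU_j$. Let $Q$ be the set of vertices of $X$ that stopped with this $j$ and $U$. For $v\in Q$, the paths ending with a level-$j$ arc carry at least $\theta$ flow. Each of them either leaves $X$, or has a last arc with tail in $X\cap I_v$. By Fact~\ref{fact:levels}, $\theta\le\gamma_v+\nu_j(X\cap I_v)$. Each $v\in Q$ contributes at most $\theta$ and has $I_v\subseteq U$. So, by Lemma~\ref{lem:overlap}, the total contribution of $Q$ is at most
\[
\sum_{v\in Q}\gamma_v+\Lambda\,\nu_j(U\cap X).
\]
By Lemma~\ref{lem:window}, it is also at most $2\Lambda\,\nu_j(U\setminus X)$. Together, these bound it by $\sum_{v\in Q}\gamma_v+2\Lambda\,\mu_{\nu_j}(U,X)$.

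Summing over the rules, and using \eqref{eq:gamma} and Lemma~\ref{lem:expander}, we get
\[
d_H^+(X)\le\Lambda\bigl(d^+(X)+z(X)\bigr)+2\Lambda\sum_{j=1}^L\sum_{U\in\cU_j}\mu_{\nu_j}(U,X)\le M^{o(1)}\bigl(d^+(X)+z(X)\bigr).
\]
Since $\lambda/\theta=2(L+1)$, this is (G2) with $K=M^{o(1)}$.

It remains to bound the running time. The hierarchy takes $L$ calls to Lemma~\ref{lem:expander}. A trial with cell $I$ takes one maximum flow of size $O(\vol(I))$. By Lemma~\ref{lem:overlap}, these sizes sum to $O(\Lambda M)$, which also bounds the number of arcs added by rules 1 and 2. Windows are located using prefix sums. Every arc added for a window, except possibly the last, goes to a vertex whose final unit is in the window. So rule 3(a) adds $O(L\Lambda M)$ arcs by Lemma~\ref{lem:window}. The total time is $M^{1+o(1)}$.
\end{proof}

\section{Directed Cut Algorithm}\label{sec:directed}

In this section we prove the following theorem. We work with the original capacities and the original $\lambda$; the rounded ones served only to compute the blocks.

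\thmAugment*

\subsection{The Greedy Solution}

List $V$ as $v_1,v_2,\dots$, with the block $B_0$ of Lemma~\ref{lem:blocks} first, then $B_1$, and so on. Put $V_j=\{v_1,\dots,v_j\}$. Define $z$ inductively by
\begin{equation}\label{eq:greedy}
z(v_j)=-\min_{X\subseteq V_j}g_j(X),\qquad\text{where }\ g_j(X)=d^+(X)+z(X\setminus\{v_j\})-\lambda\,|X\cap\{v_j\}|.
\end{equation}
Once all of $z$ is defined, the same formula makes $g_j$ a submodular function on all subsets of $V$. Call $X$ \emph{tight} if $d^+(X)+z(X)=\lambda$.

\begin{lemma}\label{lem:greedy}
The vector $z$ is integral and feasible, and $0\le z(v)\le\lambda$ for all $v$. If $z(v_j)>0$, then every minimizer in \eqref{eq:greedy} is a tight set containing $v_j$. The union of two intersecting tight sets is tight.
\end{lemma}
\begin{proof}
We have $g_j(\emptyset)=0$ and, inductively, $g_j\ge-\lambda$ on subsets of $V_j$. So $z(v_j)$ is an integer in $[0,\lambda]$. If $v_j$ is the last vertex of $X$, then
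\[
d^+(X)+z(X)=g_j(X)+z(v_j)+\lambda\ge\lambda,
\]
with equality when $X$ is a minimizer. A set without $v_j$ has $g_j\ge0$, so it is not a minimizer when $z(v_j)>0$. Finally, let $X$ and $Y$ be intersecting tight sets. By submodularity, the values of $d^++z$ on $X\cap Y$ and $X\cup Y$ sum to at most $2\lambda$. By feasibility, both equal $\lambda$.
\end{proof}

\subsection{The {\sc Solve} Subroutine}

We compute this vector $z$ by shrink-wrapping~\cite{Qua26}, adapted to the sequential dependence in \eqref{eq:greedy}. Algorithm~\ref{alg:solve} receives a list $W$ of consecutive vertices and a region $R$. We call {\sc Solve}$(B_i,\,B_0\cup\dots\cup B_i)$ for each nonempty block $B_i$, in increasing order of $i$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{{\sc Solve}$(W,R)$}\label{alg:solve}
$X\gets$ a minimizer of $\Phi(Y)=d^+(Y)+z(Y\setminus W)-\lambda|Y\cap W|$ over $Y\subseteq R$\;
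\eIf{$W$ is a single vertex $v$}{
$z(v)\gets-\Phi(X)$; if $z(v)>0$, record $X$\;
}{
Split $W$ into its first half $W_1$ and its second half $W_2$\;
{\sc Solve}$(W_1,X\setminus W_2)$\;
{\sc Solve}$(W_2,X)$\;
}
\end{algorithm}

\begin{lemma}\label{lem:solve-correct}
These calls compute the vector $z$ of \eqref{eq:greedy}. For every $v$ with $z(v)>0$, they record a tight set containing $v$.
\end{lemma}
\begin{proof}
For each $j$, fix an inclusion-minimal minimizer $S_j\subseteq V_j$ in \eqref{eq:greedy}. We show that every call with $W=\{v_a,\dots,v_b\}$ satisfies the following invariant: the values of $z$ on $V_{a-1}$ have been computed correctly, and $S_j\subseteq R\subseteq V_b$ for all $a\le j\le b$. In particular, $\Phi$ uses only known values. The invariant holds for the top call of a block once the earlier blocks are done.

Consider a call satisfying the invariant, and let $v_j\in W$ and $S=S_j$. The difference $g_j-\Phi$ is a sum of nonnegative vertex weights, namely $z(u)+\lambda$ on each $u\in W\setminus\{v_j\}$. Therefore
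\[
g_j(S)-g_j(S\cap X)\ \ge\ g_j(S\cup X)-g_j(X)\ \ge\ \Phi(S\cup X)-\Phi(X)\ \ge\ 0.
\]
The first inequality is submodularity, and the last holds because $S\cup X\subseteq R$. So $S\cap X$ is also a minimizer in \eqref{eq:greedy}, and minimality gives $S_j\subseteq X$. If $v_j\in W_1$, then $S_j\subseteq V_j$ is also disjoint from $W_2$. Thus the invariant passes to the first recursive call and, when that returns, to the second.

If $W=\{v_j\}$, then $\Phi=g_j$ and $S_j\subseteq R\subseteq V_j$. So $X$ is a minimizer in \eqref{eq:greedy}, and Lemma~\ref{lem:greedy} applies.
\end{proof}

\begin{lemma}\label{lem:solve-time}
The sum of $\vol(R)$ over all calls is $O(KM\log^2M)$.
\end{lemma}
\begin{proof}
Fix a block $B_i$. Its top call has $\vol(R)\le M$. In any of its calls, $\Phi(X)\le\Phi(\emptyset)=0$. Since $z\le\lambda$ on $W$, this gives $d^+(X)+z(X)\le2\lambda|W|$. The vector $z$ is feasible and $X\subseteq B_0\cup\dots\cup B_i$. So \eqref{eq:local} yields $\vol(X)\le2^{i+2}K|W|$.

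Both recursive calls have their regions inside $X$. The lists $W$ at one recursion depth are disjoint subsets of $B_i$. So the regions at the next depth have total volume at most $2^{i+3}K|B_i|\le8KM$. There are $O(\log M)$ depths and $O(\log M)$ blocks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:augment}]
There are $O(M)$ calls, and each takes one minimum cut of size $O(\vol(R))$. By Lemma~\ref{lem:solve-time}, the total time is $M^{1+o(1)}\log(2C)$, and the recorded sets have total size $M^{1+o(1)}$. Merge intersecting recorded sets by a connected components computation, obtaining disjoint sets $X_1,\dots,X_k$. By Lemmas~\ref{lem:greedy} and~\ref{lem:solve-correct}, these sets are tight, they cover the support of $z$, and each has $z(X_i)>0$. Hence $d^+(X_i)<\lambda$ and $z(V)=\sum_i(\lambda-d^+(X_i))$. Every feasible vector puts at least $\lambda-d^+(X_i)$ on each $X_i$, so $z$ is optimal.
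\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mincut}]
Choose any vertex as $t$, and ignore the arcs leaving it. Theorem~\ref{thm:augment} returns $k\ge1$ exactly when some nonempty set avoiding $t$ has $d^+<\lambda$, and then $X_1$ is such a set. Binary search over $\lambda\in\{1,\dots,mC+1\}$ therefore finds a minimum cut among those whose source side avoids $t$. The remaining cuts are handled by the same search in the reversed graph.
\end{proof}

\section{Cut Hierarchy Algorithm}\label{sec:hierarchy}

We now return to an undirected graph or hypergraph $G$ of size $p$.

\thmHierarchy*

\subsection{Algorithm Framework}

The hierarchy is assembled from calls to the following subroutine.

\begin{restatable}[Best-Partition]{lemma}{lemBest}\label{lem:best}
Suppose that the edge weights of a hypergraph of size $p$, and the parameter $\lambda$, are positive integers bounded by $C$. Then a $\lambda$-optimal partition can be computed deterministically in $p^{1+o(1)}\log(2C)$ time.
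\end{restatable}

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
We use the bisection scheme of~\cite{CS26}. Let $N$ be the least power of two with $N\ge n^2$, and put $\lambda_i=(2i+1)/(2N)$ for $0\le i\le Nc(E)$. These numbers are generic. Distinct critical numbers differ by more than $1/n^2$, so at most one lies between consecutive $\lambda_i$. Write $\cP_i=\cP_{\lambda_i}$. The first of these partitions is $\{V\}$, and the last consists of singletons.

A subproblem is given by indices $a<b$ and a side $S\in\cP_a$. Its input is the \emph{minor} formed from $G[S]$ by contracting the sides of $\cP_b$. We start with $G$ and the full range of indices, and we discard minors with one vertex.

If $b=a+1$, then by Lemma~\ref{lem:principal} the vertices of the minor are the children of $S$, and we record this. Otherwise, let $i=\lfloor(a+b)/2\rfloor$. Apply Lemma~\ref{lem:best} to the minor with parameter $\lambda_i$, after scaling by $2N$. The restriction of $\cP_i$ to $S$ is the unique $\lambda_i$-optimal partition of $G[S]$, and it splits no side of $\cP_b$. So this is the partition returned. Recurse on each of its sides with indices $(i,b)$, and on the result of contracting all its sides with indices $(a,i)$. Sets are represented by labels. A side receives a new label unless it is the whole minor or one of its vertices. By Lemma~\ref{lem:principal}, the recorded relations form the hierarchy.

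Each edge goes to exactly one recursive subproblem, and its size does not grow. The minors are connected, so they have no isolated vertices. Hence the minors at each depth have total size $O(p)$. There are $O(\log(pC))$ depths, and all numbers are bounded by $p^{O(1)}C$. The time bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arboricity}]
When the children of a node $S$ are recorded, $\sigma(S)$ is the total weight of the minor divided by one less than its number of vertices. The edges of this minor are those whose smallest enclosing node is $S$. Their ideal load, per unit of weight, is $1/\sigma(S)$ by definition. The strength of $G$ is $\sigma(V)$.

The fractional arboricity is $\rho=\max_{|S|\ge2}c(E[S])/(|S|-1)$. For generic $\lambda$, the partition into singletons is $\lambda$-optimal exactly when $\lambda>\rho$. By Lemma~\ref{lem:principal}, this happens exactly when $\lambda$ exceeds the strength of every non-singleton node. So $\rho$ is the largest of these strengths. The arboricity is $\lceil\rho\rceil$, by~\cite{NW64} for graphs and by~\cite{FKK03} for hypergraphs. A disconnected input has strength zero, and its components are otherwise handled separately.
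\end{proof}

\subsection{Goldberg's Network and Orientable Weights}

Fix an integer $\lambda\ge1$. A nonnegative integer vector $x$ on $E$ is \emph{sparse} if $x(E[S])\le\lambda(|S|-1)$ for every nonempty $S\subseteq V$. Under weights $x$, a partition $\cP$ has value
\begin{equation}\label{eq:value}
\lambda|V|-x(E)+\sum_{S\in\cP}\Bigl(x(E[S])-\lambda(|S|-1)\Bigr).
\end{equation}
So $x$ is sparse exactly when the partition into singletons is $\lambda$-optimal for $x$.

An \emph{orientation} of a vector $y$ on $E$ consists of integers $f_{ev}\ge0$, for $v\in e\in E$, such that $\sum_vf_{ev}=y_e$ for each edge and $\sum_ef_{ev}\le\lambda$ for each vertex.

\begin{lemma}\label{lem:fill}
Let $x\le u$ be integer vectors on $E$, with $x$ sparse. Two maximum flows of size $O(p)$ yield an integer vector $y$ with $x\le y\le u$, an orientation of $y$, and a possibly empty set $Y\subseteq V$, such that $y(E[Y])=\lambda|Y|$ and every edge with $y_e<u_e$ lies in $E[Y]$.
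\end{lemma}
\begin{proof}
Goldberg's network has arcs $(s,e)$ of capacity $x_e$, arcs $(e,v)$ of infinite capacity for $v\in e$, and arcs $(v,t)$ of capacity $\lambda$. (Any capacity above $u(E)$ serves as infinite.) A finite cut whose source side meets $V$ in $S$ has capacity at least $x(E)-x(E[S])+\lambda|S|\ge x(E)$. So a maximum flow saturates all source arcs.

Now raise the source capacities to $u$, and augment to a maximum flow without using residual arcs into $s$. Let $y_e\ge x_e$ be the flow on $(s,e)$, and let $f_{ev}$ be the flow on $(e,v)$. Let $Y$ consist of the vertices of $V$ reachable from $s$ in the final residual network. Every reachable edge node lies in $E[Y]$. This includes each edge with $y_e<u_e$, and each edge that sends flow into $Y$. The edges in $E[Y]$ send all their flow into $Y$, and each arc $(v,t)$ with $v\in Y$ is saturated. Hence $y(E[Y])=\lambda|Y|$.
\end{proof}

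\begin{lemma}\label{lem:orientable}
Given an orientation of $y$, a $\lambda$-optimal partition for the weights $y$ can be found with one call to Theorem~\ref{thm:augment} on a digraph of size $O(p)$.
\end{lemma}
\begin{proof}
Take the digraph on $V\cup E\cup\{t\}$ with arcs $(v,e)$ of capacity $f_{ev}$ and $(e,v)$ of capacity $\lambda$ for $v\in e$, and arcs $(v,t)$ of capacity $\lambda-\sum_ef_{ev}$. Consider $X=S\cup F$, where $S\subseteq V$ and $F\subseteq E$. If $F\not\subseteq E[S]$, then $d^+(X)\ge\lambda$. Otherwise $d^+(X)=\lambda|S|-y(F)$, because each $v\in V$ has total outgoing capacity $\lambda$.

Let $z$ and $X_i=S_i\cup F_i$ be the output of Theorem~\ref{thm:augment}. For any partition $\cP$, the sets $S\cup E[S]$ with $S\in\cP$ are disjoint. Feasibility of $z$ gives
\[
\sum_{S\in\cP}\Bigl(y(E[S])-\lambda(|S|-1)\Bigr)=\sum_{S\in\cP}\bigl(\lambda-d^+(S\cup E[S])\bigr)\le z(V\cup E).
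\]
Since $d^+(X_i)<\lambda$ and $X_i\ne\emptyset$, we have $F_i\subseteq E[S_i]$ and $S_i\ne\emptyset$. Therefore $\lambda-d^+(X_i)\le y(E[S_i])-\lambda(|S_i|-1)$. So the sets $S_i$, together with the remaining singletons, attain the displayed bound. By \eqref{eq:value}, they form a $\lambda$-optimal partition.
\end{proof}

\subsection{The {\sc Best-Partition} Subroutine}

Let $n$ and $m$ be the numbers of vertices and edges of the input, and assume $m\ge1$. Let $T=O(\log p)$ be the least positive integer with $2^T-1>2Tmn$. Multiply $c$ and $\lambda$ by $2Tm$, so that $\eta=\lambda/(2Tm)$ is an integer. Then
\begin{equation}\label{eq:eta}
Tm\eta=\lambda/2\qquad\text{and}\qquad(2^T-1)\eta>\lambda n.
\end{equation}
In Algorithm~\ref{alg:best}, all vectors are restricted to the surviving edges after each contraction. We call an outer iteration a \emph{sweep} and an inner iteration a \emph{round}.

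\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{{\sc Best-Partition}$(G,c,\lambda)$}\label{alg:best}
$x\gets0$\;
\While{$x\ne c$}{
$x^0\gets x$\;
\For{$i=1,\dots,T$}{
$u_e\gets\min\{c_e,\ 2x_e-x^0_e+\eta\}$ for every edge $e$\;
Apply Lemma~\ref{lem:fill} to $x$ and $u$, obtaining $y$ and its orientation\;
Apply Lemma~\ref{lem:orientable} to find a $\lambda$-optimal partition $\cP$ for $y$\;
Contract every side of $\cP$, and set $x\gets y$\;
}
}
\Return the partition given by the vertices of the contracted hypergraph\;
\end{algorithm}

Let $\OPT$ be the maximum value of a partition of the input under the weights $c$.

\begin{lemma}\label{lem:invariant}
After every round, $x$ is sparse, $x\le c$, and the maximum value of a partition of the contracted hypergraph under $c$ is $\OPT$.
\end{lemma}
\begin{proof}
These statements hold initially. No entry of $x$ ever decreases, so $x\le u$ and Lemma~\ref{lem:fill} applies. By Fact~\ref{fact:merge}(a), the sides of $\cP$ have strength at least $\lambda$ under $y$, and hence under $c\ge y$. By Fact~\ref{fact:merge}(b), contracting them preserves $\OPT$. After the contraction, the singletons are $\lambda$-optimal for $y$. So the new $x$ is sparse.
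\end{proof}

We measure progress by $\Delta=\lambda|V|-x(E)$, evaluated in the current hypergraph. Since $x$ is sparse, $\Delta$ is the maximum value of a partition under $x$. Since $x\le c$, we have $\Delta\ge\OPT$.

\begin{lemma}\label{lem:sweep}
A sweep that ends with $x\ne c$ multiplies $\Delta-\OPT+\lambda/2$ by at most $T/(T+1)$.
\end{lemma}
\begin{proof}
Let $(V_i,E_i)$ and $x^i$ be the hypergraph and the vector after $i$ rounds of the sweep. For $Y\subseteq V_i$, define
\[
s_i(Y)=\lambda|Y|-x^i(E_i[Y]),\qquad \Delta_i=s_i(V_i).
\]
The function $s_i$ is submodular, and it is nonnegative because $x^i$ is sparse. Hence it is subadditive.

Let $i\le j$, and let $Y'\subseteq V_j$ be the image of $Y\subseteq V_i$. The contractions divide $Y$ into $|Y'|$ nonempty classes. By sparsity, the edges inside these classes have $x^i$-weight at most $\lambda(|Y|-|Y'|)$. All other edges of $E_i[Y]$ survive and lie in $E_j[Y']$. Thus $\lambda|Y'|-x^i(E_j[Y'])\le s_i(Y)$, which we rewrite as
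\begin{equation}\label{eq:slack}
s_j(Y')+(x^j-x^i)(E_j[Y'])\le s_i(Y).
\end{equation}
In particular, $s_j(Y')\le s_i(Y)$, and $\Delta_i$ is nonincreasing. Put $\pi=\Delta_0-\Delta_T$. Taking $i=0$ and $Y=V_0$ in \eqref{eq:slack} gives $(x^j-x^0)(E_j)\le\pi$ for all $j$.

Let $y$ and $Y_i\subseteq V_{i-1}$ be given by Lemma~\ref{lem:fill} in round $i$. Since $y(E_{i-1}[Y_i])=\lambda|Y_i|$ and $x^{i-1}\le y\le u$,
\[
s_{i-1}(Y_i)=(y-x^{i-1})(E_{i-1}[Y_i])\le(x^{i-1}-x^0)(E_{i-1})+m\eta\le\pi+m\eta.
\]
Let $Y\subseteq V_T$ be the union of the images of $Y_1,\dots,Y_T$. Subadditivity, \eqref{eq:slack}, and \eqref{eq:eta} give
\begin{equation}\label{eq:union}
s_T(Y)\le T\pi+\lambda/2.
\end{equation}

We claim that every $e\in E_T$ with $x^T_e<c_e$ lies in $E_T[Y]$. If it does not, then $y_e=u_e<c_e$ in every round. So $x^i_e-x^0_e=2(x^{i-1}_e-x^0_e)+\eta$ for every $i$. This gives $x_e^T\ge(2^T-1)\eta>\lambda n$, contradicting sparsity.

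Since $x^T\ne c$, the claim shows that $Y\ne\emptyset$. Consider the partition of $V_T$ into $Y$ and singletons. By the claim, it has the same value under $c$ as under $x^T$. By \eqref{eq:value}, this value is $\Delta_T-s_T(Y)+\lambda$. Using \eqref{eq:union}, we get
\[
\OPT\ge\Delta_T-T\pi+\lambda/2.
\]
With $\Gamma_i=\Delta_i-\OPT+\lambda/2$, this reads $\Gamma_T\le T(\Gamma_0-\Gamma_T)$. Hence $\Gamma_T\le\frac{T}{T+1}\Gamma_0$.
\end{proof}

\lemBest*
\begin{proof}
When the algorithm stops, $c=x$ is sparse in the contracted hypergraph. So its singletons form a $\lambda$-optimal partition, whose value is $\OPT$ by Lemma~\ref{lem:invariant}.

Initially $\Delta=\lambda n$ and $\OPT\ge\lambda$. So $\Delta-\OPT+\lambda/2$ starts below $\lambda n$, and it is always at least $\lambda/2$. By Lemma~\ref{lem:sweep}, there are $O(T\log n)$ sweeps, and hence $O(\log^3p)$ rounds. Each round takes $p^{1+o(1)}\log(2C)$ time by Theorems~\ref{thm:flow} and~\ref{thm:augment}.
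\end{proof}

\section{Closing Remarks}\label{sec:closing}

We have shown that arboricity, strength, the cut hierarchy, and directed minimum cut can all be computed exactly, on weighted inputs, in deterministic almost-linear time. The randomized reductions of~\cite{FLSW26,CS26} retain one advantage: their overhead over maximum flow is polylogarithmic, while ours is $m^{o(1)}$. Our overhead comes from the guide, through the deterministic expander decomposition and the factor $2^L$ in Lemma~\ref{lem:overlap}. A guide with polylogarithmic $K$, computed deterministically with polylogarithmically many maximum flows, would close this gap for all of these problems. We do not know how to construct one. We also leave open whether an optimal tree packing or forest cover of a weighted graph can be constructed, in a compact form, in deterministic almost-linear time.

\appendix

\section{Directed Expander Decomposition (Proof of Lemma~\ref{lem:expander})}\label{sec:expander}

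We use the cut-matching game~\cite{KRV09}, with the entropy analysis of~\cite{KKOV07}. The matching player routes a circulation, which lets the cut player work in an undirected graph. There we apply the following theorem of Li and Saranurak.

\begin{theorem}[\cite{LS21}; see also \cite{LP20}]\label{thm:undirected}
Let $J$ be an undirected graph with $k\le M^{O(1)}$ vertices and edges, whose edge weights and vertex weights $\nu$ are nonnegative integers bounded by $M^{O(1)}$. In deterministic $kM^{o(1)}$ time, one can partition its vertices into clusters with two properties. The edges between clusters have total weight at most $\nu(V(J))/100$. For every cluster $T$ and every set $X$, the edges between $T\cap X$ and $T\setminus X$ have total weight at least $M^{-o(1)}\mu_\nu(T,X)$.
\end{theorem}

Fix a positive integer $\kappa\le M^{O(1)}$, to be chosen later, and a set $U\subseteq V$ with $N=\nu(U)>0$. Write $d_U(X)=w(U\cap X,U\setminus X)$. A \emph{split} is an ordered partition of $U$ in which each part has $\nu$-weight at most $5N/6$, and the backward arcs have total capacity at most $2N/\kappa$.

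\begin{lemma}\label{lem:match}
Let $U=A\sqcup B$ with $\nu(A),\nu(B)\le2N/3$. In deterministic $\vol(U)M^{o(1)}$ time, one can find either a split, or an undirected bipartite graph between $A$ and $B$ with $O(\vol(U))$ edges and integer weights, such that:
\begin{enumerate}
\item[(i)] its total weight is at least $N/10$, and each vertex $v$ has weighted degree at most $\nu(v)$;
\item[(ii)] for every $X$, the edges between $U\cap X$ and $U\setminus X$ have total weight at most $3\kappa\,d_U(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take two copies of the digraph induced on $U$, with capacities multiplied by $\kappa$. Denote the copies of $v$ by $v^1$ and $v^2$. Give each $v\in U$ a \emph{switch} arc of capacity $\nu(v)$. This arc is $(v^2,v^1)$ if $v\in A$, and $(v^1,v^2)$ if $v\in B$. The switches of $B$ have cost $-1$, and all other arcs have cost $0$. Compute an integral minimum-cost circulation. Let $f(v)$ be its flow on the switch of $v$, so that its cost is $-f(B)$.

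Suppose first that $f(B)\ge N/10$. The first copy carries a flow from the supplies $f|_A$ to the demands $f|_B$. Decompose it into cycles and $O(\vol(U))$ paths. Dynamic trees~\cite{ST83} give the endpoints and values of these paths in near-linear time. Turn each path into an edge between its endpoints, weighted by its value. This gives (i).

For (ii), let $\alpha$ be the weight between $A\cap X$ and $B\setminus X$, and let $\beta$ be the weight between $A\setminus X$ and $B\cap X$. The paths counted by $\alpha$ leave $X$, so $\alpha\le\kappa d_U(X)$. Also, $\beta-\alpha=f(B\cap X)-f(A\cap X)$. This is the net flow out of $X$ in the second copy, so it is at most $\kappa d_U(X)$. Hence $\alpha+\beta\le3\kappa d_U(X)$.

Now suppose that $f(B)<N/10$. The residual network has no negative cycle. Let $\pi$ be its distances from a new source joined to every node at cost $0$. These can be found with one more minimum-cost flow. Send one unit from the source to every node, with all capacities set to the number of nodes. An optimal flow uses only shortest-path arcs, so a search along its support gives $\pi$.

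Give each arc $(a,b)$ of the circulation network the reduced cost $\mathrm{cost}(a,b)+\pi(a)-\pi(b)$, which is an integer. Let $F$ be the set of arcs of negative reduced cost. These arcs are saturated, and arcs of positive reduced cost carry no flow. The circulation has the same total under costs and reduced costs. So $F$ has capacity at most $f(B)<N/10$. Moreover, a closed walk avoiding $F$ has nonnegative cost, so it uses no switch of $B$.

Delete from the digraph on $U$ every arc that has a copy in $F$. This deletes capacity at most $N/(10\kappa)$. Call $v$ \emph{blocked} if its switch is in $F$. The blocked vertices have $\nu$-weight at most $N/10$. No strongly connected component of the remaining digraph contains unblocked vertices of both $A$ and $B$, since these would give a closed walk that avoids $F$ and uses a switch of $B$. So each component has weight at most $2N/3+N/10\le5N/6$. The components, in topological order, form a split.
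\end{proof}

\begin{lemma}\label{lem:core}
In deterministic $\vol(U)M^{o(1)}$ time, one can find either a split, or a set $T\subseteq U$ with $\nu(T)\ge N/3$ such that $\mu_\nu(T,X)\le\kappa M^{o(1)}d_U(X)$ for every $X$.
\end{lemma}
\begin{proof}
Maintain an undirected graph $J=J_1+\dots+J_r$ on $U$, starting with $r=0$. Apply Theorem~\ref{thm:undirected} to $J$. If some cluster $T$ has $\nu(T)\ge N/3$, return it. Otherwise, add clusters to a set $A$ until $\nu(A)\ge N/3$, and put $B=U\setminus A$. Then $\nu(A),\nu(B)\le2N/3$. Apply Lemma~\ref{lem:match}. If it gives a split, return the split. Otherwise, add its bipartite graph to $J$ as $J_{r+1}$ and repeat.

We claim that $r\le10\log_2M$ throughout. The running time follows from this claim. So does the bound for a returned cluster $T$, since Theorem~\ref{thm:undirected} and property (ii) give $M^{-o(1)}\mu_\nu(T,X)\le3r\kappa\,d_U(X)$.

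To prove the claim, consider a random walk $Y_0,Y_1,\dots$, used only in the analysis. It starts at $v$ with probability $\nu(v)/N$. At step $i$, it moves from $v$ to $u$ with probability $J_i(u,v)/(2\nu(v))$, and otherwise stays at $v$. Every step is reversible with respect to $\nu/N$, so every $Y_i$ has this distribution. Write $\mathsf H$ for entropy and $\mathsf I$ for mutual information, in bits, and let $h$ be the binary entropy function. We have $\mathsf I(Y_0;Y_0)\le\log_2M$. So it suffices to show that each added graph lowers $\mathsf I(Y_0;Y_r)$ by at least $1/10$.

Let $(A,B)$ be the bipartition that produced $J_{r+1}$, and let $\xi_i$ indicate whether $Y_i\in A$. The graph $J_1+\dots+J_r$ has weight at most $N/100$ between $A$ and $B$. A union bound over the steps gives $\Pr[\xi_0\ne\xi_r]\le1/100$. Hence $\mathsf H(\xi_r\mid\xi_0)\le h(1/100)<1/10$.

By reversibility, given $Y_{r+1}=v$, the vertex $Y_r$ is on the side opposite to $v$ with probability $q_v=\deg_{J_{r+1}}(v)/(2\nu(v))\le1/2$. Since $h(q)\ge2q$ on $[0,1/2]$, property (i) gives
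\[
\mathsf H(\xi_r\mid Y_{r+1})\ge\sum_v\frac{\deg_{J_{r+1}}(v)}{N}\ge\frac15.
\]
By the Markov property and data processing,
\begin{align*}
\mathsf I(Y_0;Y_r)-\mathsf I(Y_0;Y_{r+1})&=\mathsf I(Y_0;Y_r\mid Y_{r+1})\ge\mathsf I(\xi_0;\xi_r\mid Y_{r+1})\\
&\ge\mathsf H(\xi_r\mid Y_{r+1})-\mathsf H(\xi_r\mid\xi_0)\ge\frac1{10}.\qedhere
\end{align*}
\end{proof}

\lemExpander*
\begin{proof}
We recurse on sets $U$, starting with $V$. If $\nu(U)=0$, make $U$ a final part. Otherwise apply Lemma~\ref{lem:core}. If it gives a split, recurse on the parts, keeping their order.

Suppose instead that it gives a set $T$. With two minimum cuts, find $P_1,P_2\subseteq U$ that minimize, respectively,
\[
\kappa\,d_U(P)+6\nu(T\cap P)-\nu(P)\qquad\text{and}\qquad\kappa\,d_U(U\setminus P)+6\nu(T\cap P)-\nu(P).
\]
Comparison with $P=\emptyset$ shows that $d_U(P_1)\le N/\kappa$, that $d_U(U\setminus P_2)\le N/\kappa$, and that $\nu(T\cap P_i)\le N/6$. Since $\nu(U\setminus T)\le2N/3$, we get $\nu(P_i)\le5N/6$.

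Put $U'=U\setminus(P_1\cup P_2)$, and replace $U$ by the ordered partition $(P_2,\ U',\ P_1\setminus P_2)$, omitting empty parts. Each of its backward arcs enters $P_2$ or leaves $P_1$, so these arcs have capacity at most $2N/\kappa$. Make $U'$ a final part, and recurse on the other two.

For $X\subseteq U$, compare $P_1$ with $P_1\cup X$, and $P_2$ with $P_2\cup(U\setminus X)$. Cut functions are subadditive, so the minimality of $P_1$ and $P_2$ gives
\[
\nu(U'\cap X)\le\kappa\,d_U(X)+6\nu(T\cap X),\qquad\nu(U'\setminus X)\le\kappa\,d_U(X)+6\nu(T\setminus X).
\]
Consequently, for every $X\subseteq V$,
\begin{equation}\label{eq:final-part}
\mu_\nu(U',X)\le\kappa\,d_U(X)+6\mu_\nu(T,X)\le\kappa M^{o(1)}d_U(X).
\end{equation}

Every recursive call multiplies the weight by at most $5/6$. The weights are integers, so calls of positive weight occur at no more than $D=\lceil\log_{6/5}(1+\nu(V))\rceil+1=O(\log M)$ depths. The sets $U$ at one depth are disjoint, so the running time is $M^{1+o(1)}$. Choose $\kappa=2D\Lambda$. The total backward capacity is then at most $2D\nu(V)/\kappa=\nu(V)/\Lambda$. Finally, the values $d_U(X)$ at one depth sum to at most $d^+(X)$. Summing \eqref{eq:final-part} over all calls gives
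\[
\sum_{U\in\cU}\mu_\nu(U,X)\le D\kappa M^{o(1)}d^+(X)=\Lambda M^{o(1)}d^+(X).\qedhere
\]
\end{proof}

\end{document}
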